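\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\vskip 4mm\noindent{\bf #1}\nopagebreak\vskip 3mm}

\begin{document}

\title[Asymptotic phases in disordered media]
{Finitely many asymptotic phases for reaction-diffusion equations in disordered media}
\author{Claude}
\date{Autonomous unpublished manuscript}

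\begin{abstract}
We classify the long time behavior of invading solutions of reaction-diffusion equations on the line and on cylinders. The reaction is smooth, has two stable equilibria, and depends on the space variable in an arbitrary way. Assuming only that invasion at a positive speed is possible, we prove that the medium carries a finite number $k$ of persistent fronts, and that every invading solution has an asymptotic time shift along each of them. These $k$ shifts can be prescribed freely, and two solutions converge to each other uniformly precisely when their shifts agree. No periodicity, ergodicity, or existence of a transition front is required. In particular, the result covers all smooth spatially inhomogeneous bistable and ignition reactions. We also show that its analog for temporally inhomogeneous media is false, by constructing a bistable reaction whose front-like solutions have an infinite-dimensional set of asymptotic behaviors.
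\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper is concerned with the long time dynamics of
\begin{equation}\label{1.1}
u_t=\Delta u+f(x,u)
\end{equation}
on $\Omega:=\R\times\mathbb T^{d-1}$ (the real line when $d=1$), and of its counterpart
\begin{equation}\label{1.2}
u_t=u_{xx}+f(t,u)
\end{equation}
on $\R$. Solutions will always take values in $[0,1]$ and be defined for all $t\ge t_0$, where $t_0$ may depend on the solution.

For a homogeneous bistable reaction, Fife and McLeod \cite{FM} showed that every front-like solution converges to a translate of the traveling front. In the long run the solution thus remembers a single real number about its initial datum, its \emph{phase}. We ask what takes the place of this theorem in a general medium. For \eqref{1.1} we work under the following hypothesis.

\medskip
{\it Hypothesis (H): $f$ is smooth on $\Omega\times[0,1]$ and each of its derivatives is bounded. We have $f(x,0)=f(x,1)=0$, and there is $\theta>0$ such that $f_u(x,u)\le0$ for $u\in[0,\theta]\cup[1-\theta,1]$. Finally, there are $\beta\in(0,1)$, $\ell\in\R$, and $c>0$ such that the solution with initial datum $\beta\chi_{\{x_1\le\ell\}}$ converges to $1$ uniformly on $\{x_1\le ct\}$ as $t\to\infty$.}
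\medskip

The last condition says that the medium allows propagation at some positive speed. Nothing is assumed about the zeros of $f(x,\cdot)$ or the steady states between $0$ and $1$. We let
\[
K:=\max\{1,\|f_u\|_\infty\},\qquad K_2:=\|f_{uu}\|_\infty>0,\qquad \Omega^+:=\{x\in\Omega\,|\,x_1\ge0\}.
\]

\begin{definition}\label{D1}
A solution $w$ of \eqref{1.1} is \emph{invading} if $w(t,\cdot)\to1$ locally uniformly as $t\to\infty$, and $w(t_0,x)\le Ce^{-\mu x_1}$ for some $C,\mu>0$. We write $w\preceq w'$ if
\[
\limsup_{t\to\infty}\,\sup_{x\in\Omega^+}[w(t,x)-w'(t,x)]\le0 .
\]
\end{definition}

The main examples are the smooth ones among the \emph{BI (bistable-ignition) reactions} of Zlato\v s \cite{Z17}. These vanish at $u=0,1$, are non-increasing in $u$ on $[0,\theta]$ and on $[1-\theta,1]$, and lie between two homogeneous Lipschitz reactions $f_0\le f_1$. Here $f_i(0)=f_i(1)=0$, $f_i\le0$ on $(0,\theta_i)$ and $f_i>0$ on $(\theta_i,1)$ for some $\theta_i\in(0,1)$, and $\int_0^1f_0(u)du>0$. Such a reaction is \emph{bistable} if $f_1<0$ on $(0,\theta_1)$. The same terminology is used for \eqref{1.2}.

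Let us recall what is known. In non-periodic media, convergence results have rested on \emph{transition fronts}, entire solutions which connect $0$ and $1$ across a zone of bounded width \cite{BH}. For classes of ignition and bistable reactions, these were constructed and shown to attract other solutions by Nolen and Ryzhik \cite{NR}, by Mellet, Roquejoffre, and Sire \cite{MRS}, in \cite{MNRR}, and by Zlato\v s \cite{Z13}. The work closest to ours is \cite{Z17}. It proves convergence to time shifts of a unique transition front for one-dimensional BI reactions such that $f_1(u)<c_0^2u/4$ on a certain interval, with $c_0$ the front speed for $f_0$. It also shows that some such restriction is needed for this approach. Even when $f$ is periodic and $f(x,\cdot)$ changes sign only once, solutions may have linearly growing width, and then no transition front exists.

In homogeneous and periodic media the missing front is replaced by a \emph{propagating terrace}, a stack of fronts connecting intermediate steady states. We refer to \cite{FM,RTV} and Pol\'a\v cik \cite{Pol} for the homogeneous case. In the one-dimensional periodic case, Ducrot, Giletti, and Matano \cite{DGM,GM} proved that sufficiently steep solutions converge to a terrace, with shifts of size $o(t)$. Giletti and Rossi \cite{GR1,GR2} obtained existence and uniqueness of terraces, and the spreading speeds of solutions, for non-degenerate periodic equations in any dimension. See also \cite{DM} for time-periodic reactions, and \cite{DLX} for a reduction of the dynamics to a single phase when the spatial period is large or small. For arbitrary one-dimensional media, Nadin \cite{Nad} constructed critical traveling waves, which exist even when transition fronts do not.

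None of these results describes general solutions in a non-periodic medium without a transition front. In such a medium, interfaces may split, stall, and merge infinitely often, and there need be no speeds or limiting profiles. Our first main result shows that there is nevertheless a complete classification, by finitely many numbers.

\begin{theorem}\label{T1}
Let $f$ satisfy (H). There are an integer $k$ with $1\le k\le C(d,K,c)K_2$ and a map $\Phi=(\Phi_1,\dots,\Phi_k)$ from the set of all invading solutions onto $\R^k$ such that the following hold.

(i) For any invading $w,w'$ and any $s\in\R$ we have $\Phi_j(w(\cdot+s,\cdot))=\Phi_j(w)+s$, and
\begin{equation}\label{1.3}
w\preceq w'\qquad\Longleftrightarrow\qquad \Phi_j(w)\le\Phi_j(w')\ \text{ for } j=1,\dots,k .
\end{equation}
In particular,
\[
\lim_{t\to\infty}\|w(t,\cdot)-w'(t,\cdot)\|_{L^\infty(\Omega^+)}=0\qquad\Longleftrightarrow\qquad\Phi(w)=\Phi(w').
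\]
For each $\tau\in\R^k$ there is an invading solution $U_\tau$ with $\Phi(U_\tau)=\tau$ and $\partial_tU_\tau>0$.

(ii) There are continuous functions $\xi_1,\dots,\xi_k$, with $\xi_j(t)-\xi_{j+1}(t)\to\infty$ as $t\to\infty$, such that the following holds for any invading $w,w'$ and $\tau:=\Phi(w')-\Phi(w)$. For each $j$ and $R$,
\begin{equation}\label{1.4}
\lim_{t\to\infty}\ \sup_{x\in\Omega^+,\ |x_1-\xi_j(t)|\le R}|w'(t,x)-w(t+\tau_j,x)|=0,
\end{equation}
and $w_t$ is bounded below by a positive constant on $\{x_1=\xi_j(t)\}$ for all $t$ in a set of positive lower density. Moreover, let $\xi_0:=\infty$, $\xi_{k+1}:=-\infty$, $\tau_0:=\tau_1$, and $\tau_{k+1}:=\tau_k$. Then for $j=0,\dots,k$,
\begin{equation}\label{1.5}
w(t+\min\{\tau_j,\tau_{j+1}\},x)-o(1)\le w'(t,x)\le w(t+\max\{\tau_j,\tau_{j+1}\},x)+o(1)
\end{equation}
as $t\to\infty$, uniformly in $x\in\Omega^+$ with $\xi_{j+1}(t)\le x_1\le\xi_j(t)$.
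\end{theorem}

{\it Remarks.} 1. The medium thus selects $k$ persistent fronts, located at the $\xi_j(t)$ and common to all solutions. Any other interfaces that a solution develops are asymptotically determined by these. Convergence of all invading solutions to time shifts of one solution, as in \cite{FM,Z13,Z17}, is the case $k=1$.
\smallskip

2. Let $f$ be homogeneous and made of $m$ bistable pieces whose speeds are positive and decrease strictly from the lowest piece to the highest. Then the classical results on stacks of waves \cite{FM,RTV,Pol} correspond to $k=m$, with the phases being the shifts of the individual waves. With pieces of length $1/m$, one can keep $K$ and $c$ fixed and have $K_2=O(m)$. So the linear dependence on $K_2$ is optimal, and $k$ cannot be bounded in terms of the Lipschitz constant and $c$ alone.
\smallskip

3. We do not claim a rate of convergence, nor that the $U_\tau$ are entire solutions. We have not tried to minimize the number of derivatives of $f$ that are used.
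\smallskip

In \cite{Z17} the results for \eqref{1.1} and \eqref{1.2} are parallel, with space shifts in the role of time shifts. Our second main result shows that this parallel does not extend to Theorem~\ref{T1}.

\begin{theorem}\label{T2}
There are a bistable reaction $f(t,u)$, smooth and with each derivative bounded, a solution $u$ of \eqref{1.2} which decreases in $x$ from $1$ to $0$ and decays exponentially as $x\to\infty$, and $\delta>0$, with the following property. For every $k\in\mathbb N$ and $\eps>0$ there are solutions $w_\tau$, $\tau\in[-1,1]^k$, such that $u(t,x+1)\le w_\tau(t,x)\le u(t,x-1)$ and
\[
\limsup_{t\to\infty}\|w_\tau(t,\cdot)-w_{\tau'}(t,\cdot)\|_{L^\infty}\ge\delta\max_j|\tau_j-\tau_j'|-\eps\qquad\text{for all }\tau,\tau'\in[-1,1]^k .
\]
\end{theorem}

In the setting of \cite{Z17}, Theorem \ref{T1} removes the quantitative hypothesis from the convergence result, provided the reaction is smooth.

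\begin{corollary}\label{C1}
Let $d=1$ and let $f(x,u)$ be any BI reaction that is smooth, with each derivative bounded. There are two families of time-increasing solutions, $\{U_\tau\}_{\tau\in\R^k}$ and $\{\tilde U_{\tilde\tau}\}_{\tilde\tau\in\R^{\tilde k}}$, such that the following hold for any $\beta>\theta_0$ and $C,\mu>0$.

(i) If $\beta\chi_{(-\infty,a]}(x)\le w(0,x)\le Ce^{-\mu x}$ for some $a$, then for a unique $\tau$ we have
\[
\lim_{t\to\infty}\|w(t,\cdot)-U_\tau(t,\cdot)\|_{L^\infty(\R)}=0 .
\]

(ii) If $\beta\chi_I(x)\le w(0,x)\le Ce^{-\mu|x|}$ for a long enough interval $I$ (depending on $f_0,\beta$), then for a unique pair $(\tau,\tilde\tau)$ we have
\[
\lim_{t\to\infty}\|w(t,\cdot)-U_\tau(t,\cdot)-\tilde U_{\tilde\tau}(t,\cdot)+1\|_{L^\infty(\R)}=0 .
\]
\end{corollary}

The proof of Theorem \ref{T1} uses no zero number arguments. We follow the local time shift between two solutions along the diffusion with drift $2\nabla\log U_t$, run backward in time, where $U$ is one of the solutions. For traveling waves this is the ancestral lineage process from population genetics \cite{HN}. Two estimates are central. Lemma \ref{L4} corrects the nonlinear time shift into sub-solutions of a linear equation, which makes it converge along the diffusion. Lemma \ref{L2} shows that a monotone solution must be moving at a definite rate wherever its linearization is unstable. It follows that each persistent front produces a definite amount of mass per unit time on average. The total mass grows only linearly, so there are finitely many of them.

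This conclusion can be viewed as a nonlinear relative of the decomposition-separation theorem for non-homogeneous Markov chains with boundedly many states \cite{Bla,Son}. We also use the sliding method \cite{BN,BH}, extremal entrance laws \cite{Dyn}, and sub- and super-solutions of the type introduced in \cite{FM}, with an exponential weight as in \cite{Z13,Z17}.

\section{Proof of Theorem \ref{T1}(i)}\label{S2}

We often omit the variable $x$, so $w(\cdot+s)$ is a time shift of $w$. A \emph{slab} is a set $I\times\mathbb T^{d-1}$ with $I$ a bounded interval, and the torus has unit volume. The Harnack inequality will be used in the following form. If $y>0$ solves $y_t=\Delta y+Vy$ on $(t-1,\infty)\times\Omega$ with $|V|\le K$, and $D$ is a slab of width $R$, then
\begin{equation}\label{2.1}
\sup_Dy(t)\le H\inf_Dy(t')\qquad\text{for }t'-t\in[1,2],
\end{equation}
where $H=H(d,K,R)\ge1$. We let $\lambda:=\sqrt{K+1}$.

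\head{A reference solution}

\begin{lemma}\label{L1}
There is a solution $u$ on $[-1,\infty)\times\Omega$ such that $v:=u_t>0$, each derivative of $\log v$ of positive order is bounded on $[0,\infty)\times\Omega$, and
\begin{equation}\label{2.2}
\lim_{t\to\infty}\,\inf_{x_1\le ct}u(t,x)=1,\qquad u(t,x)\le Ce^{-\lambda(x_1-2\lambda t)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(x):=\min\{1,e^{-\lambda(x_1-\ell)}\}$ and let $\tilde u$ be the solution with $\tilde u(0)=\beta\psi$. By (H) there is $T_1$ such that $\tilde u\ge\beta$ for $t\ge T_1$ and $x_1\le\ell$. Also, $\tilde u(T_1)\ge e^{-KT_1}e^{T_1\Delta}\tilde u(0)\ge\eps\psi$ for some $\eps\in(0,\beta)$. The function $\eps e^{t-T_1}\psi$ is a sub-solution on $\{x_1>\ell\}$, so $\tilde u(T)\ge\tilde u(0)$ for the $T$ with $\eps e^{T-T_1}=\beta$. Hence $\tilde u(s+T)\ge\tilde u(s)$ for all $s\ge0$.

Let $u$ be the solution with $u(0)=\max_{0\le s\le T}\tilde u(s)$. Then $u(h)\ge\max_{h\le s\le T+h}\tilde u(s)\ge u(0)$ for $h\in[0,T]$. Thus $v\ge0$, and $v>0$ for $t>0$ by the strong maximum principle. Since $\beta\psi\le u(0)\le C\psi$, the comparison principle gives \eqref{2.2}.

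We have $u(1)\le C\psi$ and $\sup u(1)<1$, while $u(t)\ge e^{-Kt}e^{t\Delta}(\beta\psi)$ gives $\liminf_{x_1\to\infty}u(t)/\psi\ge\beta e^t$. Together with \eqref{2.2} and $v>0$, this shows that $u(T_2)-u(1)\ge\eps'\psi$ for some $T_2$ and $\eps'>0$. The Harnack inequality now bounds $v(T_2+1)$ below by a multiple of $\psi$. Schauder estimates give $|v_t(T_2+1)|\le C\psi$, so $|v_t|\le Cv$ at time $T_2+1$.

We propagate this bound by Bernstein's method. Let $V:=f_u(x,u)$ and $\cL:=\partial_t-\Delta-V$, so that $\cL v=0$. All derivatives of $u$ are bounded for $t\ge1$. As $v>0$ has a bounded Hessian, we also have $|\nabla v|^2\le Cv$. For $y:=\Lambda v-Kv^2-|\nabla v|^2\mp v_t$ we compute
\[
\cL y=2|D^2v|^2+(2K-V)|\nabla v|^2-2v\nabla V\cdot\nabla v-(KV\pm f_{uu})v^2\ge2|D^2v|^2-Cv^2,
\]
with $C$ independent of $\Lambda$. Where $y<0$, we have $|\Delta v|\ge|v_t|-Kv\ge(\Lambda-C)v$. So if $\Lambda$ is large, then $\cL y\ge0$ on $\{y<0\}$ and $y(T_2+1)\ge0$. Hence $y\ge0$, and $|v_t|\le\Lambda v$ for all $t\ge T_2+1$.

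By this and \eqref{2.1}, the values of $v$ at points within unit distance in space-time are comparable. Schauder estimates then bound each derivative of $v$ by a multiple of $v$ for $t\ge T_2+3$. It remains to shift $u$ in time.
\end{proof}

The functions $u$, $v$, and $V=f_u(x,u)$ are now fixed until the end of Section \ref{S3}. By the lemma, $|u(t+r)-u(t+r')|$ is comparable to $|r-r'|v(t)$ when $r,r'$ are bounded. In particular, $v\le Ce^{-\lambda(x_1-2\lambda t)}$. Also, $v\to0$ uniformly on $\{x_1\le ct\}$ as $t\to\infty$.

\head{Instability forces motion}

Let $0<\mu\le\mu_0:=\min\{1,c/40\}$, and define
\[
\gamma:=\frac{\mu c}4,\qquad Z(t,x):=e^{-\mu x_1+\gamma t}.
\]
Note that $Z\le e^{-\gamma t}$ on $\{x_1\ge ct/2\}$. The next lemma provides a function comparable to $Z$ which is a super-solution of the linearized equation away from the set where $u$ moves at a definite rate.

\begin{lemma}\label{L2}
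There are $\delta=\delta_0(d,K,\mu)/K_2>0$ and $T_0$ with the following property. Let
\[
\cA:=\{(t,x)\,|\,v(t+1,x)\ge\delta\},\qquad
W(t,x):=\begin{cases}0&x_1\le ct/2,\\ -K&x_1>ct/2,\ (t,x)\in\cA,\\ V(t,x)+\mu^2&x_1>ct/2,\ (t,x)\notin\cA.\end{cases}
\]
Then there is a function $z$ on $[T_0,\infty)\times\Omega$, locally in $W^{1,2}_p$ for all $p<\infty$, such that
\begin{equation}\label{2.3}
z_t-\Delta z\ge Wz\qquad\text{and}\qquad Z\le z\le CZ .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa:=\mu^2$. Choose smooth functions $\chi_n(x_1)$, $n\in\mathbb Z$, with $\sum\chi_n^2=1$ and $\sum|\chi_n'|^2\le\kappa$, supported in open slabs $D_n$ of width $R=R(\mu)$. By \eqref{2.2} there is $T_0$ such that for $t\ge T_0$ we have $V(t)\le0$ on $\{x_1\le ct/2+R\}$ and $V(0)\le0$ on $\{x_1\ge ct/2\}$. Let
\[
\cE_t(\phi):=\int_\Omega\big(V(t)\phi^2-|\nabla\phi|^2\big)dx .
\]

We claim that if $t\ge T_0$ and $\cE_t(\phi)>2\kappa$ for some $\phi\in H^1_0(D_n)$ with $\|\phi\|_2=1$, then $\{t\}\times D_n\subseteq\cA$. Indeed, $D_n$ must then lie in $\{x_1>ct/2\}$, so $\cE_0(\phi)\le0$. Let $t'<t$ be the last time with $\cE_{t'}(\phi)=\kappa$, and let $J(s):=\int\phi^2\log v(s)\,dx$. For $s\in[t',t]$,
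\[
J'(s)=\int\big(V\phi^2-2\phi\nabla\phi\cdot\nabla\log v+\phi^2|\nabla\log v|^2\big)dx\ge\cE_s(\phi)\ge\kappa .
\]
Let $m:=\inf_{D_n}v(t+1)$. By \eqref{2.1} we have $\sup_{D_n}v(s)\le Hm$ for $s\in[t-1,t]$, and
\[
\sup_{D_n}v(s)\le He^{J(s+1)}\le He^{J(t)-\kappa(t-s-1)}\le H^2me^{-\kappa(t-s-1)}
\]
for $s\in[t',t-1]$. Since $|V_t|\le K_2v$, we obtain
\[
\kappa\le\cE_t(\phi)-\cE_{t'}(\phi)\le K_2\int_{t'}^t\sup_{D_n}v(s)\,ds\le K_2H^2(1+\kappa^{-1})m .
\]
This proves the claim, with $\delta_0:=\kappa^2H^{-2}(1+\kappa)^{-1}$.

It follows that $\int(W(t)\phi^2-|\nabla\phi|^2)dx\le3\kappa\|\phi\|_2^2$ for all $n$, $t\ge T_0$, and $\phi\in H^1_0(D_n)$. This is because $W(t)\le\kappa$ on any $D_n$ which meets $\{x_1\le ct/2\}$, while on any other $D_n$ we have $W\le V+\kappa$, and either $\cE_t\le2\kappa\|\cdot\|_2^2$ on $H_0^1(D_n)$ or $W(t)\equiv-K$ on $D_n$. Applying this to the functions $\chi_n\phi$ and summing (the IMS localization formula \cite{CFKS}) yields
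\begin{equation}\label{2.4}
\int_\Omega\big(W(t)\phi^2-|\nabla\phi|^2\big)dx\le4\mu^2\|\phi\|_2^2\qquad\text{for }\phi\in H^1(\Omega),\ t\ge T_0 .
\end{equation}

We now use exponential weights as in \cite{Dav}. Let $y$ solve $y_t=\Delta y+Wy$ with $y(s,x)=e^{-\mu x_1}$, where $s\ge T_0$. For $a\in\R$ let $p(x):=\mu x_1-\mu|x_1-a|$ and $\phi:=e^py$. Then
\[
\frac12\frac d{dt}\|\phi\|_2^2=\int\big(W\phi^2-|\nabla\phi|^2+|\nabla p|^2\phi^2\big)dx\le8\mu^2\|\phi\|_2^2 .
\]
Since $\|\phi(s)\|_2$ does not depend on $a$, local parabolic estimates near $x_1=a$ give $y(t,x)\le Ce^{-\mu x_1+8\mu^2(t-s)}$. Let $z$ solve $z_t=\Delta z+Wz+(K+\gamma)Z$ with $z(T_0)=Z(T_0)$. Then $z\ge Z$ because $Z$ is a sub-solution of this problem, and $z\le CZ$ by Duhamel's formula and $8\mu^2<\gamma$.
\end{proof}

We always have $f_u-W\le2K$. The definitions of $\cA$ and $W$ also show that for each $M$ there is $\delta_M>0$ such that, for large $t$,
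\begin{equation}\label{2.5}
\begin{gathered}
f_u(x,r)\le W(t,x)\qquad\text{whenever}\quad x_1>ct/2,\quad v(t,x)\le\delta_M,\\
\text{and}\quad r\in[0,1]\cap[u(t-M,x)-\delta_M,\,u(t+M,x)+\delta_M].
\end{gathered}
\end{equation}
Until the last part of this section we take $\mu:=\mu_0$.

\head{Trapped solutions}

For $T\ge M\ge1$, let $\cS(T,M)$ be the set of solutions $w$ with $u(t-M)\le w(t)\le u(t+M)$ at $t=T$, and hence for all $t\ge T$. Let $\cS$ be the union of these sets. Its elements are invading, and it is invariant under time shifts. For $w\in\cS(T,M)$, define $\tau_w(t,x)\in[-M,M]$ by
\[
w(t,x)=u(t+\tau_w(t,x),x).
\]
We will first prove the theorem for solutions in $\cS$. In the next two lemmas the constants depend on $M$, but not on $T$ or on the solutions.

\begin{lemma}\label{L3}
There are $T_M$ and $C$ such that for $w\in\cS(T,M)$ and $t\ge T+T_M$ we have $C^{-1}v\le w_t\le Cv$. Each derivative of $\tau_w$ is uniformly bounded for $t\ge T+1$.
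\end{lemma}

\begin{proof}
The difference $w-u$ is $O(v)$ and solves a linear equation. By Schauder estimates, each of its derivatives is $O(v)$ for $t\ge T+1$. Repeated differentiation of $w-u=\int_0^{\tau_w}v(t+r,x)dr$ now proves the second claim.

Let $S:=t+\tau_w$, $b:=\nabla\log v$, and $g:=\partial_t\log v$. Then $w_t=v(S,x)S_t$ and
\begin{equation}\label{2.6}
S_t=1+\Delta S+2b(S,x)\cdot\nabla S+g(S,x)|\nabla S|^2 .
\end{equation}
We need a uniform positive lower bound on $S_t$ when $t-T$ is large. Suppose there is none. Passing to a limit of translates, we obtain a solution $S$ on $\R\times\Omega$ of an equation of the form \eqref{2.6}, such that $|S-t|\le M$ and $S_t(0,0)\le0$. Its derivatives are bounded, and so are the coefficients and their derivatives.

Let $h_*\in[0,2M]$ be the smallest number such that $S(\cdot+h)\ge S$ for all $h\ge h_*$. Assume that $h_*>0$. Then $\inf[S(\cdot+h_*)-S]=0$, because $S_t$ is bounded. After taking another limit of translates, we may assume that this infimum is attained at $(0,0)$. Equation \eqref{2.6} is autonomous, so $S(\cdot+h_*)-S\ge0$ solves a linear parabolic equation with bounded coefficients. It therefore vanishes for $t\le0$, which contradicts $|S-t|\le M$.

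Thus $h_*=0$, so $S_t\ge0$ and $S_t(0,0)=0$. The strong maximum principle gives $S_t=0$ for $t\le0$, which is again a contradiction.
\end{proof}

After increasing $T_M$ by $2M$, we can define for $U,w\in\cS(T,M)$ and $t\ge T+T_M$ the relative time shift $\sigma=\sigma_{U,w}\in[-2M,2M]$ by
\begin{equation}\label{2.7}
w(t-\sigma(t,x),x)=U(t,x),\qquad\text{that is,}\qquad\sigma(t,x)=\tau_w(t-\sigma(t,x),x)-\tau_U(t,x).
\end{equation}
By Lemma \ref{L3}, $1-\sigma_t\ge C^{-1}$, and each derivative of $\sigma$ and of $\log U_t$ of positive order is uniformly bounded. Let
\[
L_U:=\partial_t-\Delta-2\nabla\log U_t\cdot\nabla .
\]

\begin{lemma}\label{L4}
We have $|L_U\sigma|\le C|\nabla\sigma|$. There are also $a,\eta,A>0$ such that the functions
\[
\Theta^\pm:=e^{A(\pm\sigma+\eta B)},\qquad\text{where }B:=\cosh(a\sigma_t)-1+|\nabla\sigma|^2\ge0,
\]
satisfy $L_U\Theta^\pm\le0$ for $t\ge T+T_M$.
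\end{lemma}

\begin{proof}
Write $L:=L_U$. The function $S$ given by $w(t,x)=U(S(t,x),x)$ satisfies $S=t+\sigma(S,x)$, and solves \eqref{2.6} with $U_t$ in place of $v$. Implicit differentiation, with $\alpha:=(1-\sigma_t)^{-1}$, gives $S_t=\alpha$, $\nabla S=\alpha\nabla\sigma$, and $\Delta S=\alpha(\Delta\sigma+2\nabla\sigma_t\cdot\nabla S+\sigma_{tt}|\nabla S|^2)$. Therefore
\begin{equation}\label{2.8}
L\sigma=2\alpha\nabla\sigma\cdot\nabla\sigma_t+\big(\alpha^2\sigma_{tt}+\alpha\,\partial_t\log U_t\big)|\nabla\sigma|^2 .
\end{equation}
Let $P:=|\nabla\sigma|$, $G:=|\nabla\sigma_t|$, and $Q:=|D_x^2\sigma|$, which are all bounded. From \eqref{2.8} and its first derivatives we get
\[
|L\sigma|\le C(PG+P^2),\quad|\sigma_t|\le C(P+Q),\quad|L\sigma_t|\le C(P+G^2),\quad|L\nabla\sigma|\le C(P+Q).
\]
The first of these proves the first claim.

Fix this $C\ge1$, and let $a:=16C$ and $F(r):=\cosh(ar)-1$. Then $F''\ge1$ and $|F'|\le F''/a$. Below, $F',F''$ are evaluated at $\sigma_t$, and $C'$ denotes constants independent of $\eta\in(0,1]$. Since $|F'|\le C'|\sigma_t|$, we have
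\[
L[F(\sigma_t)]\le C'P(P+Q)-\tfrac12F''G^2\qquad\text{and}\qquad L[P^2]\le2CP(P+Q)-2Q^2 .
\]
Hence $LB\le C'P^2-\frac12F''G^2$, and $q:=\pm\sigma+\eta B$ satisfies
\[
Lq\le CPG+C'P^2-\tfrac\eta2F''G^2 .
\]
If $4\eta Q\le1$, then $P\le|\nabla q|+\eta|F'|G+\frac12P$, and so $P\le2|\nabla q|+2\eta F''G/a$. This yields
\[
Lq\le2C|\nabla q|G+8C'|\nabla q|^2+\eta F''G^2\Big(\frac18+\frac{8C'\eta F''}{a^2}-\frac12\Big).
\]
For small $\eta$ the last bracket is at most $-\frac14$. Then $Lq\le A|\nabla q|^2$ with $A:=8C'+4C^2/\eta$, which means that $Le^{Aq}\le0$.
\end{proof}

\head{Tracks}

Fix $U\in\cS$, and consider times $t\ge t_U$ with $t_U$ large. Constants in this part may depend on $U$. The operator $L_U$ defines a diffusion on $\Omega$ which runs backward in time, with generator $\Delta+2\nabla\log U_t\cdot\nabla$. Its drift is bounded and smooth. For $s\le t$, let $\pi(t,x;s,\cdot)$ be its distribution at time $s$ when it is started from $x$ at time $t$.

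A \emph{flow} is a family $\rho=(\rho_t)_{t\ge t_U}$ of probability measures on $\Omega$ with $\rho_s=\int\pi(t,x;s,\cdot)\rho_t(dx)$ for all $s\le t$. By Kolmogorov's theorem, it determines a continuous process $(X_t)_{t\ge t_U}$ such that $X_t$ has law $\rho_t$, and conditionally on $(X_r)_{r\ge t}$, the path $(X_s)_{s\le t}$ is the above diffusion started from $(t,X_t)$. If $\Theta$ is bounded and smooth with $L_U\Theta\le0$, then $\Theta(t,X_t)$ is a reverse sub-martingale. So it converges almost surely as $t\to\infty$, and its expectation is non-increasing in $t$.

We need to exclude flows which stay in the tails of $U$. Let $Y:=z/U_t$. For each fixed $t$ we have $Y(t,x)\to\infty$ as $|x_1|\to\infty$, because $U_t$ is bounded and $\lambda>\mu$. Let $\cB:=\{(t,x)\,|\,f_u(x,U(t,x))>W(t,x)\}$. For large $t$ we have $U\ge1-\theta$ on $\{x_1\le ct/2\}$. Hence \eqref{2.5} shows that $x_1>ct/2$ and $v>\delta_M$ on $\cB$, so that $Y\le Ce^{-\gamma t}$ there. By \eqref{2.3},
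\[
L_UY\ge(W-f_u(x,U))Y\ge-2K\chi_\cB Y\ge-Ce^{-\gamma t}.
\]
It\^o's formula (in Krylov's form) and Fatou's lemma now give, for the diffusion started from $(t,x)$,
\begin{gather}
\EE\,Y(s,X_s)\le Y(t,x)+C_*e^{-\gamma s},\label{2.9}\\
\EE\Big[Y(s,X_s)\exp\Big(-2K\int_s^t\chi_\cB(r,X_r)dr\Big)\Big]\le Y(t,x).\label{2.10}
\end{gather}

Let $\cK_U$ be the set of flows with $\liminf_{t\to\infty}\int Y(t)d\rho_t=0$. By \eqref{2.9}, this condition is equivalent to
\begin{equation}\label{2.11}
\int Y(s)\,d\rho_s\le C_*e^{-\gamma s}\qquad\text{for all }s\ge t_U .
\end{equation}
This bound gives tightness for each $s$, and it is preserved by weak limits. So is the definition of a flow, by the Feller property. Hence $\cK_U$ is convex and compact in the product of the weak topologies. A \emph{track of $U$} is the process $X$ associated with an extreme point of $\cK_U$.

\begin{lemma}\label{L5}
(i) Every tail event of a track $X$ of $U$, as $t\to\infty$, has probability $0$ or $1$. Almost surely, the set $\{t\,|\,(t,X_t)\in\cB\}$ has lower density at least $\gamma/(4K)$.

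(ii) Let $t_n\to\infty$ and $Y(t_n,x_n)\to0$. If $\Theta$ is bounded and smooth with $L_U\Theta\le0$ for large $t$, then $U$ has a track $X$ such that almost surely
\[
\limsup_{n\to\infty}\Theta(t_n,x_n)\le\lim_{t\to\infty}\Theta(t,X_t).
\]
\end{lemma}

\begin{proof}
(i) Let $\Gamma$ be a tail event with $0<\PP(\Gamma)<1$. Conditioned on $\Gamma$ or on its complement, $X$ is again the process of a flow. These two flows are bounded by multiples of $\rho$, so they belong to $\cK_U$. Extremality forces both to equal $\rho$. Hence conditioning on $\Gamma$ does not change the law of $X$, and $\PP(\Gamma)=\PP(\Gamma\,|\,\Gamma)=1$, a contradiction.

Since $\inf_\Omega Y(t_U)>0$, estimates \eqref{2.10} and \eqref{2.11} give
\[
\PP\Big(\int_{t_U}^n\chi_\cB(r,X_r)dr\le\frac{\gamma n}{4K}\Big)\le Ce^{-\gamma n/2}.
\]
The second claim follows from the Borel--Cantelli lemma.

(ii) By \eqref{2.9}, a subsequence of the families $\pi(t_n,x_n;s,\cdot)$ converges to some $\rho\in\cK_U$. From $\Theta(t_n,x_n)\le\int\Theta(s,y)\pi(t_n,x_n;s,dy)$ we see that, if the subsequence realizes the upper limit, this limit is at most
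\[
I(\rho):=\inf_s\int\Theta(s)\,d\rho_s=\lim_{s\to\infty}\int\Theta(s)\,d\rho_s .
\]
The functional $I$ is affine and upper semi-continuous on $\cK_U$. By Bauer's maximum principle, it attains its maximum at an extreme point. For the corresponding track, $\lim_{t\to\infty}\Theta(t,X_t)$ is almost surely constant by (i), so it equals this maximum.
\end{proof}

The hypothesis of (ii) holds whenever $t_n\to\infty$ and $\inf_nv(t_n,x_n)>0$, because then $x_n\in\{x_1>ct_n/2\}$ for large $n$.

Tracks do exist. Indeed, let $U=u$ and let $x_n$ have first coordinate $cn/2$. By \eqref{2.2}, for large $n$ there is $t_n\le n$ with $v(t_n,x_n)\ge\frac1{2n}$. Then $t_n\to\infty$ by the exponential bound on $v$, and $Y(t_n,x_n)\le Cne^{-\gamma n}$. So (ii) applies with $\Theta\equiv0$.

We say that a function $h$ \emph{converges to $a$ along $X$} if almost surely, for each $R$,
\[
\lim_{t\to\infty}\ \sup_{|s-t|\le R,\ |y-X_t|\le R}|h(s,y)-a|=0 .
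\]

\begin{lemma}\label{L6}
Let $X$ be a track of $U$. For every $w\in\cS$, the functions $\sigma_{U,w}$ and $\tau_w$ converge to deterministic constants along $X$.
\end{lemma}

\begin{proof}
Let $\sigma:=\sigma_{U,w}$. Since $2A\sigma=\log\Theta^+-\log\Theta^-$, Lemmas \ref{L4} and \ref{L5}(i) show that $\sigma(t,X_t)\to a$ almost surely, for some constant $a$.

Fix $R\ge1$ and $\eps>0$. Call $(t,x)$ bad if $|\sigma(s,y)-a|\ge\eps$ for some $s\in[t-R,t-R^{-1}]$ and $|y-x|\le R$. The drift and $\nabla\sigma$ are bounded. Hence the diffusion started from a bad point satisfies $|\sigma(s,X_s)-a|\ge\eps/2$ at this time $s$ with probability at least some $p=p(R,\eps)>0$. Apply the strong Markov property when the diffusion, run backward from time $t_2$, first hits a bad point. This gives
\[
p\,\PP\big((t,X_t)\text{ is bad for some }t\in[t_1,t_2]\big)\le\PP\Big(\sup_{s\ge t_1-R}|\sigma(s,X_s)-a|\ge\frac\eps2\Big).
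\]
Let $t_2\to\infty$ and then $t_1\to\infty$. We find that almost surely, every locally uniform limit $\bar\sigma$ of translates $\sigma(t_n+\cdot,X_{t_n}+\cdot)$ with $t_n\to\infty$ equals $a$ for $t\le0$. By Lemma \ref{L4}, $|\bar\sigma_t-\Delta\bar\sigma|\le C|\nabla\bar\sigma|$, so the maximum principle gives $\bar\sigma\equiv a$.

This proves the claim for $\sigma_{U,w}$. The claim for $\tau_w$ follows from \eqref{2.7} and $\tau_U=-\sigma_{U,u}$.
\end{proof}

\head{Counting the phases}

Let $X$ be a track of any $U\in\cS$. Its \emph{phase} is the map $\Phi_X:\cS\to\R$ which sends $w$ to the limit of $\tau_w$ along $X$. It is non-decreasing in $w$, and $\Phi_X(w(\cdot+s))=\Phi_X(w)+s$. By \eqref{2.7} and interpolation, $\sigma_{U,w}$ converges to $\Phi_X(w)-\Phi_X(U)$ along $X$, and its derivatives converge to $0$. Thus the functions from Lemma \ref{L4} satisfy, almost surely,
\begin{equation}\label{2.12}
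\lim_{t\to\infty}\Theta^\pm(t,X_t)=e^{\pm A(\Phi_X(w)-\Phi_X(U))}.
\end{equation}

The process $X_{\cdot+s}$ is a track of $U(\cdot+s)$ and has the same phase. So every phase comes from a \emph{normalized} track, meaning one with $\Phi_X(U)=0$. Along a normalized track we have $f_u(x,U)-V\to0$. The definitions of $W$ and $\cB$ then show that $(t,X_t)\in\cB$ implies $(t,X_t)\in\cA$ for large $t$. By Lemma~\ref{L5}(i), almost surely
\begin{equation}\label{2.13}
\{t\,|\,(t,X_t)\in\cA\}\ \text{ has lower density at least }\ \frac\gamma{4K}.
\end{equation}
The point is that neither $\cA$ nor this bound depends on $U$.

Let $X^1,\dots,X^m$ be independent normalized tracks with distinct phases. For $i\ne j$, some $\tau_w$ has different limits along $X^i$ and $X^j$, so almost surely
\begin{equation}\label{2.14}
\lim_{t\to\infty}|X^i_t-X^j_t|=\infty .
\end{equation}
If $(t,X^i_t)\in\cA$, then \eqref{2.1} gives $v(t+2)\ge\delta/H$ on the slab of unit width centered at $X_t^i$, with $H=H(d,K,1)$. For large $t$ these slabs are disjoint and lie in $\Omega^+$. Hence \eqref{2.13} and \eqref{2.2} yield
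\[
m\,\frac\gamma{4K}\,\frac\delta H\le\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{\Omega^+}v\,dx\,dt\le\limsup_{T\to\infty}\frac1T\int_{\Omega^+}u(T,x)\,dx\le2\lambda .
\]
So the tracks of all the solutions in $\cS$ together have only finitely many phases $\Phi_1,\dots,\Phi_k$, and $1\le k\le C(d,K,c)K_2$. Let $\Phi:=(\Phi_1,\dots,\Phi_k)$, and fix independent normalized tracks $X^1,\dots,X^k$ with these phases.

We can now prove \eqref{1.3} for $w,w'\in\cS$. Suppose that $\Phi_j(w)>\Phi_j(w')$ for some $j$. Then $w-w'$ is bounded below by a positive constant at the points $(t,X_t^j)\in\cA$ with $t$ large, so $w\not\preceq w'$.

Conversely, let $\Phi_j(w)\le\Phi_j(w')$ for all $j$, and take $U:=w'$ and $\sigma:=\sigma_{U,w}$. By \eqref{2.7} we have $w-w'\le Cv\max\{\sigma,0\}$. So if $w\not\preceq w'$, there are points $(t_n,x_n)$ with $t_n\to\infty$ at which both $v$ and $\sigma$ are bounded below by a positive constant. Then $\limsup_n\Theta^+(t_n,x_n)>1$. But by \eqref{2.12}, the limit of $\Theta^+$ along any track of $U$ is at most $1$. This contradicts Lemma \ref{L5}(ii).

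Apply \eqref{1.3} to time shifts, and note that $|w_t|$ is bounded for $t\ge t_0+1$ by a constant depending only on $f$. We obtain, with $C=C(f)$,
\begin{equation}\label{2.15}
\limsup_{t\to\infty}\|w(t)-w'(t)\|_{L^\infty(\Omega^+)}\le C\max_j|\Phi_j(w)-\Phi_j(w')| .
\end{equation}

\head{All values of the phases occur}

The next lemma says that when a solution is started at a late time, its $j$th phase is determined by its initial values near $X^j$.

\begin{lemma}\label{L7}
Fix $j$ and $M$. Let $T_n\to\infty$, $w_n\in\cS(T_n,M)$, and $a_n\in[-M,M]$. Assume that for each $R$,
\[
\sup_{|x-X^j_{T_n}|\le R}|\tau_{w_n}(T_n,x)-a_n|\to0\qquad\text{in probability.}
\]
Then $\Phi_j(w_n)-a_n\to0$.
\end{lemma}

\begin{proof}
Let $X:=X^j$ be a track of $U$, with $\Phi_j(U)=0$. After increasing $M$, we have $U\in\cS(T_n,M)$ for large $n$. The function $D_n:=|w_n-u(\cdot+a_n)|$ is comparable to $|\tau_{w_n}-a_n|v$, and $D_n(T_n+s)\le e^{Ks}e^{s\Delta}D_n(T_n)$. Since $\log v$ is Lipschitz, the Gaussian decay of the heat kernel shows that for each $R$, we have $\tau_{w_n}-a_n\to0$ in probability, uniformly for $t\in[T_n,T_n+R]$ and $|x-X_{T_n}|\le R$.

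Let $T_n':=T_n+T_M+1$. The distances $|X_{T_n'}-X_{T_n}|$ are tight, and $\tau_U$ converges to $0$ along $X$. By \eqref{2.7}, $\sigma_{U,w_n}-a_n\to0$ in probability, uniformly on the unit neighborhood of $(T_n',X_{T_n'})$. By interpolation, the first derivatives of $\sigma_{U,w_n}$ at this point also converge to $0$ in probability. Let $\Theta_n^\pm$ be the functions from Lemma \ref{L4} for $U,w_n$, whose constants do not depend on $n$. Then \eqref{2.12} and the sub-martingale property give
\[
e^{\pm A\Phi_j(w_n)}\le\EE\,\Theta^\pm_n(T_n',X_{T_n'})=e^{\pm Aa_n}+o(1).\qedhere
\]
\end{proof}

The $\Phi_j$ are distinct, so there are $y_1,\dots,y_m\in\cS$ for which the $k$ points $p_j:=(\Phi_j(y_1),\dots,\Phi_j(y_m))$ are distinct. Take continuous $\chi_j:\R^m\to[0,1]$ with disjoint supports and $\chi_j=1$ near $p_j$. For $a\in[-M,M]^k$ and large $T$, let $w^{T,a}\in\cS(T,M)$ be the solution with
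\[
\tau_{w^{T,a}}(T,x)=\sum_{j=1}^ka_j\,\chi_j\big(\tau_{y_1}(T,x),\dots,\tau_{y_m}(T,x)\big).
\]
Lemmas \ref{L6} and \ref{L7} show that $\Phi(w^{T,a})\to a$ as $T\to\infty$, uniformly in $a$.

The map $a\mapsto\Phi(w^{T,a})$ is continuous. Indeed, at time $T':=T+T_M+1$ we have $|w^{T,a}-w^{T,a'}|\le C|a-a'|v$. So by Lemma \ref{L3}, if $|a-a'|$ is small, $w^{T,a'}$ lies between the shifts $w^{T,a}(\cdot\pm C|a-a'|)$ at time $T'$, and hence at all later times.

Given $\tau\in\R^k$, let $M:=1+\max_j|\tau_j|$. For large $T$, the map $a\mapsto\tau+a-\Phi(w^{T,a})$ sends $[-M,M]^k$ into itself. By Brouwer's theorem it has a fixed point $a$. The restriction $U_\tau$ of $w^{T,a}$ to $t\ge T+T_M$ satisfies $\Phi(U_\tau)=\tau$ and $\partial_tU_\tau>0$.

\head{General invading solutions}

It remains to show that each invading solution $w$ converges to some $U_\tau$. Choose $\mu\in(0,\mu_0]$ such that $w(t_0)\le Ce^{-\mu x_1}$. In this part $\gamma,Z,W,z$ correspond to this $\mu$.

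\begin{lemma}\label{L8}
For any $M,N\ge1$ and $\eta\in(0,\theta/2]$ there are $T_*$ and $C$ such that the following holds for $T\ge T_*$, with $\zeta:=\min\{Nz,\eta\}$. Let $U\in\cS(T-1,M)$ satisfy $U_t\ge v/N$ for $t\ge T-1$. Let $\tilde w$ be a solution with $\pm[\tilde w(T)-U(T)]\le\zeta(T)$ on $\Omega^+$. In the $-$ case, assume also that $\tilde w\ge1-\eta$ for $x_1=0$ and $t\ge T$. Then
\[
\pm\big[\tilde w(t)-U(t\pm Ce^{-\gamma T})\big]\le\zeta(t)\qquad\text{on }\Omega^+\text{ for all }t\ge T .
\]
\end{lemma}

\begin{proof}
Let $s(t):=C_1\int_T^te^{-\gamma r}dr$, with $C_1$ chosen below, and let $w^\pm(t):=U(t\pm s(t))\pm\zeta(t)$. Take $T_*$ so large that $s\le1$, that $u(t-M-1)\ge1-\eta$ on $\{x_1\le ct/2\}$, and that $Nz<\min\{\eta,\delta_{M+1}\}$ on $\{x_1\ge ct/2\}$. Since $W=0$ on $\{x_1\le ct/2\}$, we have $\zeta_t-\Delta\zeta\ge W\zeta$ in the weak sense. So wherever $w^\pm\in[0,1]$,
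\[
\pm\big[w^\pm_t-\Delta w^\pm-f(x,w^\pm)\big]\ge s'(t)\,U_t(t\pm s(t))+(W-f_u(x,r))\zeta,
\]
with some $r$ between $U(t\pm s(t))$ and $w^\pm$.

The last term is non-negative when $x_1\le ct/2$, because then $r\ge1-\theta$. By \eqref{2.5}, it is also non-negative when $x_1>ct/2$ and $v\le\delta_{M+1}$. At all other points it is at least $-2KN z\ge-Ce^{-\gamma t}$, while $U_t(t\pm s(t))$ is bounded below by a positive constant. Hence for a large $C_1$ independent of $T$, the function $w^+$ is a super-solution and $w^-$ is a sub-solution. On $\{x_1=0\}$ we have $\zeta=\eta$, so $w^+\ge1$ and $w^-\le1-\eta$ there. The comparison principle on $\Omega^+$ finishes the proof.
\end{proof}

We first use the lemma with $U=u$, $N=1$, and a large $T$. We have $w(t_0)\le Z(T)$, and $u(T)\ge1-\eta$ wherever $\zeta(T)=\eta$. Thus $w(t_0)\le u(T)+\zeta(T)$. On the other hand, $u(T)-\zeta(T)$ is less than $1$, and it is negative outside a compact subset of $\Omega^+$. So it is at most $w(t)$ for all large $t$. We can therefore apply the two cases of the lemma to two time shifts of $w$. As time shifts of $z$ are comparable to $z$, we get $M,N$ such that
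\begin{equation}\label{2.16}
u(t-M)-\min\{Nz(t),\eta\}\le w(t)\le u(t+M)+Nz(t)\qquad\text{on }\Omega^+
\end{equation}
for all large $t$. Since $\eta$ is arbitrary, $w\to1$ uniformly on $\{0\le x_1\le ct/2\}$.

Fix $\eta:=\theta/2$ and the corresponding $M$. For large $T$, let $w^T\in\cS(T,M)$ be the solution with
\[
w^T(T)=\min\big\{\max\{w(T),u(T-M)\},\,u(T+M)\big\}.
\]
By \eqref{2.16} and $Z\ge1$ on $\{x_1\le0\}$, we have $|w-w^T|\le CZ$ on $\Omega$ at time $T$. Hence $|w-w^T|\le N'z$ at time $T':=T+T_M+1$, with $N'$ independent of $T$. For large $T$ we also have $|w-w^T|\le\eta$ on $\Omega^+$ at that time, because both functions are close to $1$ for $0\le x_1\le cT'/2$, and $z$ is small for larger $x_1$. By Lemma \ref{L3}, we can apply Lemma \ref{L8} at time $T'$ with $U=w^T$. This yields
\[
\limsup_{t\to\infty}\|w(t)-w^T(t)\|_{L^\infty(\Omega^+)}\le Ce^{-\gamma T},
\]
where on $\{0\le x_1\le ct/2\}$ we used that both solutions converge to $1$.

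Along some sequence $T\to\infty$, the points $\Phi(w^T)\in[-M,M]^k$ converge to some $\tau$. Then \eqref{2.15} shows that $\|w(t)-U_\tau(t)\|_{L^\infty(\Omega^+)}\to0$. Such $\tau$ is unique by \eqref{1.3} for $\cS$, and we define $\Phi(w):=\tau$. All the claims in Theorem \ref{T1}(i), as well as \eqref{2.15}, now carry over from $\cS$ to all invading solutions.

\section{Proof of Theorem \ref{T1}(ii)}\label{S3}

The $\xi_j$ will be typical paths of the tracks. Let $\Xi_j(t)$ be the first coordinate of $X^j_t$. By \eqref{2.14} and continuity, $\Xi_i-\Xi_j$ almost surely tends to $\infty$ or to $-\infty$ when $i\ne j$. The sign is deterministic. Indeed, for any continuous $\xi$, the probability $p_i(\xi)$ that $\Xi_i-\xi\to\infty$ is $0$ or $1$ by Lemma \ref{L5}(i). It depends only on the values of $\xi$ at large times, so $p_i(\Xi_j)$ is almost surely constant by the same lemma. We can therefore label the phases so that $\Xi_j-\Xi_{j+1}\to\infty$ almost surely.

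By Fubini's theorem, we can choose a realization $(\xi_1,\dots,\xi_k)$ of $(\Xi_1,\dots,\Xi_k)$ such that:
\begin{itemize}
\item[(a)] $\xi_j-\xi_{j+1}\to\infty$, and \eqref{2.13} holds for each of the chosen paths;
\item[(b)] $\tau_{U_p}$ converges to $p_j$ along the $j$th path, for all $j$ and all $p\in\mathbb Q^k$;
\item[(c)] almost surely, $\Xi_i-\xi_j\to\infty$ for $i<j$, and $\Xi_i-\xi_j\to-\infty$ for $i>j$.
\end{itemize}
Any invading $w$ converges to $U_{\Phi(w)}$ on $\Omega^+$, and by parabolic estimates so do their time derivatives on $\{x_1\ge1\}$. So the claim about $w_t$ follows from (a) and Lemmas \ref{L1} and \ref{L3}. By \eqref{2.15}, it suffices to prove \eqref{1.4} and \eqref{1.5} when $w,w'\in\{U_p\,|\,p\in\mathbb Q^k\}$. In that case \eqref{1.4} follows from (b).

To prove the upper bound in \eqref{1.5}, fix $j\in\{0,\dots,k\}$. Let $J:=\{j,j+1\}\cap\{1,\dots,k\}$ and $a>\max_{i\in J}\tau_i$, and define
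\[
\bar w(t,x):=\begin{cases}\max\{w'(t,x),w(t+a,x)\}&\xi_{j+1}(t)\le x_1\le\xi_j(t),\\ w(t+a,x)&\text{otherwise.}\end{cases}
\]
By (b), for large $t$ we have $w'<w(\cdot+a)$ near the curves $\xi_i$ with $i\in J$. So $\bar w$ is a continuous sub-solution of \eqref{1.1} for large $t$. Let $w^T$ be the solution with $w^T(T)=\bar w(T)$. Then $\bar w\le w^T$, and $w^T\in\cS(T,M)$ with $M$ independent of $T$.

For each $i$ and $R$, the probability that $\bar w(T)=w(T+a)$ on the ball of radius $R$ around $X^i_T$ tends to $1$ as $T\to\infty$. For $i\notin J$ this is due to (c). For $i\in J$ it is due to Lemma \ref{L6} and $\tau_i<a$. Lemma \ref{L7} now gives $\Phi_i(w^T)\to\Phi_i(w)+a$ for all $i$. From this, $\bar w\le w^T$, and \eqref{2.15} we conclude that $\bar w\preceq w(\cdot+a)$.

Letting $a$ decrease to $\max_{i\in J}\tau_i$ proves the upper bound. The lower bound is obtained in the same way, using a minimum and $a<\min_{i\in J}\tau_i$.

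\section{Proof of Theorem \ref{T2}}\label{S4}

We will prescribe $u$ and read off $f$ from it. The solution has three steps, located at $a(t)\le m(t)\le b(t)$. In the exponential tails of the middle step, spatial shifts are transported along \emph{rays}, which are the solutions of
\[
x'=2\sgn(x-m(t)).
\]
The middle step spends most of the time to the left of a widening strip of rays, so the strip travels to the right. From time to time the step sweeps quickly across the strip and back. This makes the shifts stored on the rays visible in $L^\infty$, without mixing them.

\head{The three steps}

Let $N$ be a large absolute constant and $s:=N^2/2$. We construct piecewise linear $a\le m\le b$, with slopes at most $s$ in absolute value, such that
\begin{equation}\label{4.1}
a'\ge1,\qquad a'=N-\frac{1+m'}N\ \text{ when }a<m,\qquad b'=-m'\ \text{ when }m<b .
\end{equation}
Along with them we construct two rays $r<\tilde r$. The construction proceeds in cycles. At the start of the $n$th cycle, with $L=L_n:=\tilde r-r$ and $y:=(m+b)/2$, we require
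\begin{equation}\label{4.2}
a=m,\qquad r-a\in[\tfrac12L,L],\qquad y-r\in[\tfrac72L,\tfrac92L].
\end{equation}
We begin at $t=0$ with any such configuration. Each cycle has three stages.

\emph{Stage 1} lasts for time $L$. Here $b=2y-m$, and $a=m$ moves with the constant speed in $[\frac32,2]$ for which $r-a=L$ at the end. Let $y'$ be the value of $r+4L$ at the end of this stage. At that time $\tilde r+\frac12L\le y<y'$.

In \emph{Stage 2}, $m'=s$ until $m=y'$. The speed of $a$ is given by \eqref{4.1}, and $b=\max\{2y-m,m\}$.

In \emph{Stage 3}, $m'=-s$ until $m=a$. The speed of $a$ is given by \eqref{4.1}, and $b=2y'-m$.

Stage 2 lasts for time $10L/N^2$, and Stage 3 is shorter. During these two stages $a$ advances by between $4L/N$ and $20L/N$, while each ray moves by at most $40L/N^2$. Each passage of $m$ across the strip $[r,\tilde r]$ multiplies all distances between its rays by $\frac{s+2}{s-2}$. Hence $L_{n+1}=(\frac{s+2}{s-2})^2L_n$, and for large $N$, \eqref{4.2} holds at the start of the next cycle. Note that $\sum_nL_n^{-1}<\infty$.

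Throughout the $n$th cycle, all $x\in[r,\tilde r]$ satisfy
\begin{equation}\label{4.3}
x-a\ge\tfrac12L,\qquad m-x\le5L,\qquad\tfrac12(m+b)-x\ge\tfrac13L .
\end{equation}
Finally, we convolve $a,m,b$ with an even mollifier supported in an interval of length $\frac1{10s}$. The first relation in \eqref{4.1} is preserved, and the other two still hold when $m-a>1$ and $b-m>1$, respectively. For large $n$ the rays in the strip are unaffected, because $m$ changes its slope only far from it, and \eqref{4.3} holds up to errors of at most $1$.

\head{The reaction}

Let $f_*$ be a smooth homogeneous bistable reaction with front speed $1$, which is affine with negative slope near $0$ and near $1$. Let $\theta_0$ be its zero in $(0,1)$, and let $\phi$ be its front profile, so that $\phi''+\phi'+f_*(\phi)=0$. Then $\int_0^1f_*>0$, and $1-\phi$ is exactly exponential near $-\infty$. After a translation, $\phi(x)=e^{-\nu x}$ for large $x$, with some $\nu>0$. For a large constant $\Gamma$, let
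\[
v_0(t,x):=\begin{cases}\Gamma e^{-\nu(x-a)}&x<a,\\ e^{-N(x-a)}+e^{x-m}&a<x<m,\\ e^{m-x}+e^{x-b}&m<x<b,\\ e^{-2s(x-b)}&x>b.\end{cases}
\]
By \eqref{4.1}, on each of these intervals that is longer than $1$, the quotient $(\partial_tv_0-\partial_x^2v_0)/v_0$ depends only on $t$.

Take a smooth $\omega:\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$, and a smooth $\psi\ge0$ with unit integral supported in $[-1,1]$. Define
\[
\chi:=\omega(x-a)\,\omega(x-m)\,\omega(x-b),\qquad v:=\chi v_0+1-\chi+\kappa(t)\psi(x-a),
\]
where $\kappa(t)$ is chosen so that $\int_{a-2}^\infty v\,dx=\Gamma e^{2\nu}/\nu$. If $\Gamma$ is large, then $\kappa\ge0$. The function $v>0$ is smooth, and each of its derivatives is $O(v)$. It is bounded below within distance $3$ of $a,m,b$. For a large constant $p$, let
\[
u(t,x):=\begin{cases}\phi(x-a+p)&x\le a-2,\\ \nu\Gamma^{-1}e^{-\nu p}\int_x^\infty v(t,x')\,dx'&x\ge a-2.\end{cases}
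\]
The two formulas agree on $[a-3,a-2]$. So $u$ is smooth, and it decreases in $x$ from $1$ to $0$. Define $f$ by $f(t,u(t,x)):=u_t-u_{xx}$. Only large times matter, so we may define $f$ for all $t\in\R$ by a smooth reparametrization of time which is the identity for large $t$.

For $x\ge a-2$ we have $f_u=(v_t-v_{xx})/v$. Hence $f(t,\cdot)$ is affine on each range of values that $u$ takes on an interval to the right of $a$ and at distance more than $2$ from $a,m,b$. It is also affine near $u=1$. At all other points $|u_x|$ is bounded below. It follows that $f$ is smooth, with each derivative bounded.

Near $u=0$ we have $f=(2sb'-4s^2)u$, with slope at most $-2s^2$. Let $\eps_0:=\phi(p-2)$. For $u=\phi(x)\ge\eps_0$,
\[
f(t,u)=f_*(u)+(a'-1)|\phi'(x)|\ge f_*(u).
\]
This also shows that $f(t,1)=0$ and $f_u<0$ near $u=1$. On $[0,\eps_0]$ we have $|f-f_*|\le Cu$, with $C$ independent of $p$. Therefore
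\[
f\ge f_0:=f_*-C\min\{u,\max\{2\eps_0-u,0\}\}.
\]
For large $p$ we have $2\eps_0<\theta_0$ and $\int_0^1f_0>0$. A suitable $f_1\ge f$ exists because $f$ is Lipschitz and has a uniformly negative slope near $0$. So $f$ is a bistable reaction.

\head{The shifts persist}

A function $u(t,x+\varsigma(t,x))$ is a sub-solution of \eqref{1.2} wherever
\[
\varsigma_t-\varsigma_{xx}-\frac{u_{xx}}{u_x}(t,x+\varsigma)\,(2\varsigma_x+\varsigma_x^2)\ge0,
\]
and a super-solution wherever the opposite inequality holds. Let $q$ denote any of the values $\frac{u_{xx}}{u_x}(t,x+\varsigma)$ with $|\varsigma|\le5$. By \eqref{4.3}, in the strip and for large $n$,
\begin{equation}\label{4.4}
|q|\le C_0,\qquad\text{and}\qquad q=-\sgn(x-m)+O(e^{-L/2})\quad\text{when }|x-m|\ge7 .
\end{equation}
Here $C_0$ depends only on $\omega$, so we may assume that $N$ was chosen with $s\ge2C_0+2$.

Let $R(t,x)$ be constant along rays and affine in $x$ at the start of each cycle, with $R=0$ on $r$ and $R=1$ on $\tilde r$. It is defined in a neighborhood of the strip. It is affine in $x$ on each side of $m(t)$, with slopes at most $1/L$. Let $\tilde R$ be its convolution in $x$ with an even mollifier supported in $[-1,1]$.

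Given $k$, consider the tubes $\{\frac{j-1}k\le R\le\frac jk\}$, $j=1,\dots,k$. Let $w_\tau$ be the solution which equals $u(t,x+\tau_j)$ in the $j$th tube, and $u$ outside the strip, at the start of a cycle with a large index $n_0$. Then $u(t,x+1)\le w_\tau\le u(t,x-1)$ at all later times.

In the $j$th tube let $G:=12k^2(\tilde R-\frac{2j-1}{2k})^2$. Since $R_t+2\sgn(x-m)R_x=0$, estimate \eqref{4.4} gives
\[
|G_x|\le\frac CL,\qquad|G_t-G_{xx}-2qG_x|\le\frac C{L^2}+\frac CL\chi_{\{|x-m|\le7\}},
\]
with $C$ depending on $k$. The last term is absent in Stage 1. To absorb it in the other stages, let $\eta(x):=(1+e^{-x})^{-1}$, and let $H$ be $0$, $\eta(m-x)$, and $\eta(x-m)$ in Stages 1, 2, and 3, respectively. In the last two stages
\[
H_t-H_{xx}-2qH_x\ge(s-1-2C_0)\,\eta'(x-m)\ge\eta'(x-m).
\]

Now let $h:=G+C_1H/L+E(t)$. The function $E$ starts from $0$, satisfies $E'=C_2/L^2$, and jumps up by $C_1/L$ at the end of each stage. Then $h$ has only upward jumps. If $C_1$ and then $C_2$ are large, depending on $k$, we have within each stage
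\[
h_t-h_{xx}-2qh_x\ge C_0h_x^2 .
\]
Also, $0\le h-G\le C\sum_{n\ge n_0}L_n^{-1}$. So for large $n_0$ we have $0\le h\le4$ in the tube and $h\ge2$ on its lateral boundary. The comparison principle, applied stage by stage, gives
\[
u(t,x+\tau_j+h)\le w_\tau(t,x)\le u(t,x+\tau_j-h)\qquad\text{in the $j$th tube.}
\]

On the central ray of the tube, $h$ is uniformly as small as we wish if $n_0$ is large. That ray meets $m$ twice in every cycle. Evaluating $w_\tau-w_{\tau'}$ at these points proves the theorem, with $\delta:=\inf_{|x-m(t)|\le2}|u_x(t,x)|>0$.

\section{Proof of Corollary \ref{C1}}\label{S5}

We use the classical spreading results for $u_t=u_{xx}+f_0(u)$ from \cite{AW,FM}, as in \cite{Z17}. Let $c_0>0$ be the front speed for $f_0$, and let $c\in(0,c_0)$ and $\beta>\theta_0$. A solution with initial datum at least $\beta\chi_{(-\infty,a]}$ converges to $1$ uniformly on $\{x\le ct\}$. One with initial datum at least $\beta\chi_I$, for $I$ long enough, does so on $\{|x|\le ct\}$.

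Since $f\ge f_0$, both $f(x,u)$ and $f(-x,u)$ satisfy (H). Theorem \ref{T1} gives the family $U_\tau$ and, after reflection, the family $\tilde U_{\tilde\tau}$. Because $U_\tau\in\cS$, it converges to $1$ uniformly on $\R^-$. Likewise, $\tilde U_{\tilde\tau}\to1$ uniformly on $\R^+$.

In (i), $w$ is invading and converges to $1$ uniformly on $\R^-$, so the claim follows from Theorem \ref{T1}(i). In (ii), both $w$ and its reflection are invading, and the claim follows by applying Theorem \ref{T1}(i) on each half-line.

\end{document}
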